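\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,url}
\usepackage[margin=28mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\SO{\mathrm{SO}}
\newcommand\dist{\operatorname{dist}}
\newcommand\diam{\operatorname{diam}}
\newcommand\ip[2]{\langle #1,#2\rangle}

\begin{document}

\title{Regular simplices on deformed spheres\\ and tetrahedra of prescribed shape}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove that every topologically embedded $2$-sphere in $\R^3$ contains the vertices of a regular tetrahedron. It also contains the vertices of a similar copy of every tetrahedron with a plane of symmetry, of every tetrahedron whose opposite edges are equal, and of every rectangle. In all dimensions, the boundary of a bounded open set in $\R^n$ contains the vertices of a regular $n$-simplex whose circumradius is at least the inradius of the set; this bound is sharp. Finally, every length metric on $S^2$ has four equidistant points.
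\end{abstract}

\section{Introduction}

Which polytopes can be placed with all their vertices on a deformed sphere? The question is a relative of the square peg problem \cite{Shn,Mat}. It also arises from the topological Borsuk problem \cite{Soi}, which for $\R^3$ would be settled by finding four equidistant points for every metric that induces the usual topology.

Let us say that a set \emph{inscribes} a polytope $T$ if it contains the vertices of a similar copy of~$T$. Every Jordan curve in the plane inscribes every triangle (Meyerson \cite{Mey}, Nielsen \cite{Nie}). Every $C^1$-embedded $(n-1)$-sphere in $\R^n$ inscribes every $n$-simplex (Gromov \cite{Gro}; see also \cite{CDM}). The smooth result does not pass to continuous embeddings by approximation, since the simplices may shrink to a point.

For continuous embeddings of $S^2$ in $\R^3$, the strongest earlier result we know is due to Blagojevi\'c and Ziegler \cite{BZ}: the image contains four distinct points whose distances satisfy
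\begin{equation}\label{eq:BZ}
d_{12}=d_{23}=d_{34}=d_{41}\qquad\text{and}\qquad d_{13}=d_{24}.
\end{equation}
The ratio $d_{13}/d_{12}$, and hence the shape of the tetrahedron, is not controlled. The analogous results of Angel and Borja \cite{AB} for $p$-gons also leave the shape open. We show that the shape can be prescribed. A \emph{disphenoid} is a tetrahedron in which any two opposite edges have the same length.

\begin{theorem}\label{Th:sphere}
Let $f:S^2\to\R^3$ be continuous and injective. Then $f(S^2)$ inscribes the regular tetrahedron. More generally, it inscribes every tetrahedron that has a plane of symmetry, every disphenoid, and every rectangle.
\end{theorem}

In particular, \eqref{eq:BZ} can be solved for every value of $d_{13}/d_{12}$ in $(0,\sqrt2\,]$, which is the whole range possible in Euclidean space. The value $1$ gives the regular tetrahedron, and $\sqrt2$ gives the square.

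For regular simplices we need no assumption on the dimension or on the topology of the boundary, and we obtain the optimal bound on the size.

\begin{theorem}\label{Th:simplex}
Let $U\subset\R^n$ be a non-empty bounded open set. Then $\partial U$ contains the vertices of a regular $n$-simplex whose circumradius is at least the radius of the largest open ball in $U$. Moreover, every point of some open dense subset of $\partial U$ is a vertex of a regular $n$-simplex with all vertices on $\partial U$.
\end{theorem}

Disphenoids and rectangles can even be placed around a given point.

\begin{theorem}\label{Th:disphenoid}
Let $U\subset\R^3$ be a bounded open set, let $o\in U$, and let $T$ be a disphenoid or a rectangle. Then $\partial U$ contains the vertices of a similar copy of $T$ such that $o$ lies on the segment from its center to one of its vertices. In particular, its circumradius is at least $\dist(o,\partial U)$.
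\end{theorem}

A round ball shows that both size bounds are sharp. Our last result needs no ambient space.

\begin{theorem}\label{Th:length}
For every length metric on $S^2$ that induces the usual topology, there are four distinct points whose six mutual distances are equal.
\end{theorem}

\begin{remark}
The proof of Theorem \ref{Th:simplex} builds on the induction of Yamabe and Yujob\^o \cite{YY}, who move a point from the bottom to the top of a level set in a cylinder. Starting from a ball that touches the boundary is an idea from the planar case \cite{Mey,Nie}. The new point is that a spherical cap of the right size survives every step of the induction. The proof of Theorem \ref{Th:length} uses Shnirelman's bordism method \cite{Shn}, with a distinction between large and small solutions in the spirit of Matschke \cite{Mat}.
\end{remark}

\begin{remark}
We do not settle the case of all tetrahedra, nor that of all metrics on $S^2$ (see Section~\ref{Sec:final}). The theorem of \cite{BZ} is valid for every metric. We strengthen it for the Euclidean metric of $\R^3$ and for length metrics.
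\end{remark}

\section{Introducing the topological questions}

In this section we reduce Theorems \ref{Th:simplex} and \ref{Th:disphenoid} to two topological statements. For a non-empty bounded open set $U\subset\R^n$ put
\[
h(x)=\begin{cases}\phantom{-}\dist(x,\partial U),&x\in U,\\ -\dist(x,\partial U),&x\notin U.\end{cases}
\]
This function is continuous, and its zero set is $\partial U$.

\subsubsection*{Frames and caps.}

Let $k\ge0$ and $0\le c<1$. A \emph{$c$-frame} in $S^k$ consists of $k+1$ points $y_0,\dots,y_k\in S^k$ with $\ip{y_i}{y_j}=c$ for $i\ne j$. A \emph{$c$-cap} is a set
\[
D(z)=\{y\in S^k\mid \ip yz\ge\kappa(k,c)\},\qquad z\in S^k,\qquad \kappa(k,c)=\sqrt{\frac{1+kc}{k+1}}.
\]
These are the caps circumscribed about $c$-frames. For $k=0$, frames and caps are single points.

We call a continuous function $F:S^k\times[0,1]\to\R$ \emph{$c$-admissible} if $F(\cdot,0)\ge0$ on some $c$-cap and $F(\cdot,1)\le0$ on all of $S^k$. It \emph{vanishes on a $c$-frame} if there are a $c$-frame $y_0,\dots,y_k$ and a single $t\in[0,1]$ such that $F(y_i,t)=0$ for all $i$.

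\begin{proposition}\label{prop:simplex}
Suppose that every $\frac12$-admissible function on $S^{n-1}\times[0,1]$ vanishes on a $\frac12$-frame. Then Theorem \ref{Th:simplex} holds.
\end{proposition}

\begin{proof}
Let $x\in\partial U$ and $r_0>0$ be such that $x+r_0D(z)\subset\overline U$ for some $\frac12$-cap $D(z)$. Choose $r_1>\max(r_0,\diam U)$ and put
\[
F(y,t)=h\big(x+((1-t)r_0+tr_1)\,y\big).
\]
This function is $\frac12$-admissible. So there are $r\ge r_0$ and a $\frac12$-frame $y_0,\dots,y_{n-1}$ with $x+ry_i\in\partial U$ for all $i$. Together with $x$, these points form a regular $n$-simplex of edge length $r$.

Now let $B\subset U$ be an open ball of radius $R$ that touches $\partial U$ at $x$, and write its center as $x+Rz$. A point $x+ry$ with $|y|=1$ lies in $\overline B$ exactly if $\ip yz\ge r/(2R)$. So we may take
\[
r_0=2R\,\kappa(n-1,\tfrac12)=R\sqrt{2(n+1)/n},
\]
which is the edge length of a regular $n$-simplex of circumradius $R$. A largest ball in $U$ gives the first claim.

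For the second claim, consider the set of all $x\in\partial U$ such that $x+rD(z)\subset U$ for some $r>0$ and some $z$. It is open in $\partial U$, and all its points are vertices by the first paragraph. It contains every point at which a ball in $U$ touches $\partial U$. Such points are dense in $\partial U$: take a nearest boundary point of a point of $U$ close to a given point of $\partial U$.
\end{proof}

Thus Theorem \ref{Th:simplex} follows from the next result. Its special case in which $c=0$ and $F(\cdot,0)\ge0$ on the whole sphere is essentially the lemma of \cite{YY}.

\begin{theorem}\label{Th:frames}
For all $k\ge0$ and $0\le c<1$, every $c$-admissible function on $S^k\times[0,1]$ vanishes on a $c$-frame.
\end{theorem}

\subsubsection*{A representation of the Klein four-group.}

Let $V\subset\SO(3)$ be the subgroup of the four diagonal matrices. Every disphenoid and every rectangle is invariant under the half-turns about three mutually perpendicular axes. Up to similarity, its vertex set is therefore an orbit $Vv$ of four distinct unit vectors.

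Let $\R^V$ be the space of functions $\varphi:V\to\R$, with the action $(\delta\cdot\varphi)(\gamma)=\varphi(\delta\gamma)$. With $w=(1,1,1)$, the map
\[
\R^V\longrightarrow\R\oplus\R^3,\qquad
\varphi\longmapsto\tfrac12\Big(\sum_{\gamma}\varphi(\gamma),\ \sum_\gamma\varphi(\gamma)\,\gamma w\Big),
\]
is an equivariant isometry, where $V$ acts trivially on $\R$ and by rotations on $\R^3$. Hence the action of $V$ on the unit sphere $S^3\subset\R^V$ extends to an action of $\SO(3)$. This action fixes the two poles $(\pm1,0)$, which correspond to the constant functions.

We call a continuous map $\alpha:\SO(3)\times[0,1]\to S^3$ \emph{polar} if $\alpha(g,0)=(1,0)$ and $\alpha(g,1)=(-1,0)$ for all $g$. It is \emph{equivariant} if $\alpha(g\delta,t)=\delta\cdot\alpha(g,t)$ for all $\delta\in V$.

\subsubsection*{A family of test maps.}

Assume that $o=0\in U\subset\R^3$. For $s\in[0,1]$ define
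\[
\tau_s:\SO(3)\times[0,\infty)\longrightarrow\R^V,\qquad
\tau_s(g,\lambda)(\gamma)=h\big(\lambda g(\gamma v-sv)\big).
\]

\begin{proposition}\label{prop:disphenoid}
Suppose that no equivariant polar map is homotopic, through polar maps, to a non-surjective map. Then Theorem \ref{Th:disphenoid} holds.
\end{proposition}

\begin{proof}
If $\tau_s(g,\lambda)=0$, then $\lambda>0$, since $h(0)>0$. The similarity $x\mapsto\lambda g(x-sv)$ then maps $Vv$ into $\partial U$ and maps the point $sv$ of the segment $[0,v]$ to $o$, as required.

Assume that no $\tau_s$ has a zero. For $\gamma\neq1$ the point $\gamma v$ is not on the segment $[0,v]$. So there is a $\Lambda>0$ with $\tau_s(g,\Lambda)(\gamma)<0$ for all $s$, all $g$ and all $\gamma\ne1$. For $\lambda\in[\Lambda,\Lambda+1]$, redefine $\tau_s(g,\lambda)$ by linear interpolation from $\tau_s(g,\Lambda)$ to the constant function $-1$. The values at $\gamma\ne1$ stay negative, so no zero is created.

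Dividing by the norm and rescaling $[0,\Lambda+1]$ to $[0,1]$, we obtain a homotopy $\alpha_s$ of polar maps. The map $\alpha_0$ is equivariant. The map $\alpha_1$ misses the function with value $-1$ at $\gamma=1$ and value $0$ elsewhere. Indeed, for $\lambda\le\Lambda$ we have $\tau_1(g,\lambda)(1)=h(0)>0$, and for $\lambda\ge\Lambda$ the other three values are negative. This contradicts the hypothesis.
\end{proof}

So Theorem \ref{Th:disphenoid} is reduced to the following statement.

\begin{theorem}\label{Th:polar}
No equivariant polar map $\SO(3)\times[0,1]\to S^3$ is homotopic, through polar maps, to a non-surjective map.
\end{theorem}

\section{Proof of Theorem \ref{Th:frames}}

We first shrink the zero set to a connected set. Then we let one point of the frame travel along this set and find the remaining points by induction.

\subsection{Connected zero sets}

The following lemma is a standard consequence of unicoherence. We include the proof.

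\begin{lemma}\label{lem:connected}
Let $X$ be a connected, locally path-connected metric space with finite fundamental group. Let $F:X\to\R$ be continuous, and let $A_+,A_-\subset X$ be non-empty connected sets with $F>0$ on $A_+$ and $F<0$ on $A_-$. Then there is a continuous function $G:X\to\R$, with $G>0$ on $A_+$ and $G<0$ on $A_-$, whose zero set is a non-empty connected subset of $F^{-1}(0)$.
\end{lemma}

\begin{proof}
Let $W$ be the component of $\{F>0\}$ that contains $A_+$, and let $O$ be the component of $X\setminus\overline W$ that contains $A_-$. Both sets are open, and
\[
\emptyset\neq L:=\partial O\subset\partial W\subset F^{-1}(0).
\]
Every component of $X\setminus\overline W$ has a boundary point in $\overline W$, so $X\setminus O$ is connected. Thus $X$ is the union of the closed connected sets $\overline O$ and $X\setminus O$, which intersect in $L$.

Suppose that $L$ is the disjoint union of non-empty closed sets $L_0$ and $L_1$. Choose a continuous $u:X\to[0,1]$ with $u=0$ on $L_0$ and $u=1$ on $L_1$. The maps $e^{\pi iu}$ on $\overline O$ and $e^{-\pi iu}$ on $X\setminus O$ agree on $L$, so they define a map $X\to S^1$. As $\pi_1(X)$ is finite, this map has the form $e^{\pi i\psi}$ with $\psi:X\to\R$ continuous. Then $\psi-u$ is constant on $\overline O$, and $\psi+u$ is constant on $X\setminus O$. So $u$ is constant on $L$, a contradiction.

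Hence $L$ is connected. Put $G=-\dist(\cdot,L)$ on $O$ and $G=\dist(\cdot,L)$ on $X\setminus O$.
\end{proof}

\subsection{Frames and caps in a link}

Let $k\ge1$ and $y\in S^k$. The points of $S^k$ that have inner product $c$ with $y$ are
\[
\iota_y(e)=cy+\sqrt{1-c^2}\,e,\qquad e\in S(y^\perp)\cong S^{k-1}.
\]
Put $c'=c/(1+c)$.

\begin{lemma}\label{lem:link}
\textup{(a)} If $e_1,\dots,e_k$ is a $c'$-frame in $S(y^\perp)$, then $y,\iota_y(e_1),\dots,\iota_y(e_k)$ is a $c$-frame in $S^k$.

\noindent\textup{(b)} If $y$ lies on the boundary of a $c$-cap $D(z)$, then $\iota_y^{-1}(D(z))$ is a $c'$-cap in $S(y^\perp)$.
\end{lemma}

\begin{proof}
Part (a) follows from $c^2+(1-c^2)c'=c$. For (b), let $\kappa=\kappa(k,c)<1$ and write $z=\kappa y+\sqrt{1-\kappa^2}\,z'$ with $z'\in S(y^\perp)$. Then $\ip{\iota_y(e)}z\ge\kappa$ is equivalent to
\[
\ip e{z'}\ \ge\ \frac{\kappa(1-c)}{\sqrt{(1-c^2)(1-\kappa^2)}}
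=\sqrt{\frac{1+kc}{k(1+c)}}=\kappa(k-1,c'),
\]
where we used $1-\kappa^2=k(1-c)/(k+1)$.
\end{proof}

\subsection{The induction}

We use induction on $k$, for all $c$ simultaneously. For $k=0$ the claim is the intermediate value theorem.

Let $k\ge1$, and let $F$ be $c$-admissible with cap $D(z)$. The space of $c$-frames is compact, so it suffices to treat $F+\eta(1-2t)$ for every $\eta>0$. Thus we may assume that $F>0$ on $D(z)\times\{0\}$ and $F\le-\eta$ on $S^k\times\{1\}$.

The function $\max(F,-\eta)$ has the same zeros as $F$. It descends to the ball obtained by collapsing $S^k\times\{1\}$ to a point. Applying Lemma \ref{lem:connected} to this ball, we obtain a continuous function $G$ on $S^k\times[0,1]$ that is positive on $D(z)\times\{0\}$, negative on $S^k\times\{1\}$, and whose zero set $L\subset F^{-1}(0)$ is compact and connected. Let $t_0$ and $t_1$ be the smallest and the largest value of $t$ on $L$.

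\smallskip\noindent\emph{The top of $L$.} Choose a point $(q,t_1)\in L$. The function $G$ has no zero on the connected set $S^k\times(t_1,1]$, so it is negative there. Hence
\begin{equation}\label{eq:top}
G(\cdot,t_1)\le0\quad\text{on } S^k.
\end{equation}

\noindent\emph{The bottom of $L$.} We claim that there is a point $(p,t_0)\in L$ such that
\begin{equation}\label{eq:bottom}
G(\cdot,t_0)\ge0\quad\text{on a $c$-cap that has $p$ on its boundary.}
\end{equation}
If $t_0>0$, then $G>0$ on $S^k\times[0,t_0)$. So $G(\cdot,t_0)\ge0$ everywhere, and any $(p,t_0)\in L$ will do. If $t_0=0$, let $p$ be a zero of $G(\cdot,0)$ nearest to $z$. Its spherical distance $R$ from $z$ exceeds the spherical radius $\rho$ of a $c$-cap, and $G(\cdot,0)\ge0$ on the closed cap of radius $R$ about $z$. On a shortest arc from $p$ to $z$, take the point at distance $\rho$ from $p$. The $c$-cap centered there lies in the cap of radius $R$ and has $p$ on its boundary. This proves \eqref{eq:bottom}.

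\smallskip\noindent\emph{From the bottom to the top.} Let $\varepsilon>0$. Since $L$ is connected, the open set $\{|G|<\varepsilon\}$ contains a path $(y(s),t(s))$, $s\in[0,1]$, from $(p,t_0)$ to $(q,t_1)$. Choose linear isometries $A_s:\R^k\to y(s)^\perp$ that depend continuously on $s$, and define
\[
F':S^{k-1}\times[0,1]\longrightarrow\R,\qquad F'(e,s)=G\big(\iota_{y(s)}(A_se),\,t(s)\big).
\]
By \eqref{eq:top}, \eqref{eq:bottom} and Lemma \ref{lem:link}(b), the function $F'$ is $c'$-admissible. By induction, $F'(\cdot,s)$ is zero on a $c'$-frame for some $s$. Lemma \ref{lem:link}(a) now gives a $c$-frame in $S^k$ on which $|G(\cdot,t(s))|<\varepsilon$.

Letting $\varepsilon\to0$ and passing to a convergent subsequence, we see that $G$ vanishes on a $c$-frame. Since $L\subset F^{-1}(0)$, so does $F$. This proves Theorem \ref{Th:frames}, and with it Theorem \ref{Th:simplex}.\qed

\section{Proof of Theorem \ref{Th:polar}}\label{Sec:polar}

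We compare two maps out of $\SO(3)$ in integral cohomology. For a unit vector $e\in\R^3$ let $p_e:\SO(3)\to S^2$ be given by $p_e(g)=ge$, and let $q:\SO(3)\to\SO(3)/V$ be the quotient map.

\begin{lemma}\label{lem:H2}
On $H^2(\,\cdot\,;\Z)$ we have $p_e^*\ne0$ and $q^*=0$.
\end{lemma}

\begin{proof}
The map $p_e$ is the unit tangent bundle of $S^2$, whose Euler number is $2$. By the Gysin sequence, the image of $p_e^*$ is $\Z/2$.

The quotient $\SO(3)/V$ is a closed orientable $3$-manifold whose fundamental group is the quaternion group $Q_8$. So $H_2(\SO(3)/V;\Z)\cong H^1(\SO(3)/V;\Z)=0$, and the universal coefficient theorem gives
\[
H^2(\SO(3)/V;\Z)=\operatorname{Ext}(H_1(\SO(3)/V;\Z),\Z).
\]
On fundamental groups, $q$ induces the inclusion of $\{\pm1\}$ in $Q_8$. This is the commutator subgroup, so $q_*=0$ on $H_1$. By naturality, $q^*=0$ on $H^2$.
\end{proof}

A polar map can be viewed as a map $\Sigma\,\SO(3)\to\Sigma S^2=S^3$ of unreduced suspensions. For a polar map $\alpha$ put
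\[
\widehat\alpha(g,t)=g\cdot\alpha(g,t).
\]
Since $\SO(3)$ fixes the poles, $\widehat\alpha$ is polar as well, and the construction respects homotopies of polar maps.

Let $\alpha$ be equivariant. Then $\widehat\alpha(g\delta,t)=g\delta^2\cdot\alpha(g,t)=\widehat\alpha(g,t)$ for all $\delta\in V$. So $\widehat\alpha$ factors through $\Sigma q$, and by Lemma \ref{lem:H2} it induces zero on $H^3(\,\cdot\,;\Z)$.

Suppose that $\alpha$ is homotopic, through polar maps, to a map $\beta$ that misses a point $b$. This point is not a pole, so we can choose $e$ such that the polar map
\[
\mu(g,t)=(\cos\pi t,\ e\sin\pi t)
\]
also misses $b$. The linear homotopy in $S^3\setminus\{b\}\cong\R^3$ joins $\beta$ to $\mu$ through polar maps. Hence $\widehat\alpha\simeq\widehat\mu=\Sigma p_e$, which is non-zero on $H^3(\,\cdot\,;\Z)$ by Lemma \ref{lem:H2}. This contradiction proves Theorem \ref{Th:polar}, and with it Theorem \ref{Th:disphenoid}.\qed

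\section{Proof of Theorem \ref{Th:sphere}}\label{Sec:mirror}

Let $M=f(S^2)$. By the Jordan--Brouwer theorem, $\R^3\setminus M$ has two components, each with boundary $M$. Let $U$ be the bounded one. Theorem \ref{Th:disphenoid} covers disphenoids and rectangles.

It remains to treat a tetrahedron $T=v_1v_2v_3v_4$ with a plane of symmetry. Since the vertices are not coplanar, the reflection fixes two of them, say $v_1$ and $v_2$, and exchanges the other two. So $v_4$ arises from $v_3$ by a rotation about the line $v_1v_2$ through an angle $\theta\in(0,\pi)$. Put
\[
\beta=\angle v_2v_1v_3\in(0,\pi),\qquad \ell=|v_3-v_1|/|v_2-v_1|.
\]

\subsection{The configuration space}

For distinct $x,y\in M$ let $u(x,y)=(y-x)/|y-x|$. Consider the circle bundle
\[
E=\{(x,y,e)\mid x,y\in M,\ x\ne y,\ e\in S^2,\ e\perp u(x,y)\}
\]
over the space of pairs of distinct points of $M$. Let $\varrho:E\to E$ rotate $e$ about $u(x,y)$ through the angle $\theta$, and define
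\[
P:E\to\R^3,\qquad P(x,y,e)=x+\ell\,|y-x|\,\big(u(x,y)\cos\beta+e\sin\beta\big).
\]
For every $\omega=(x,y,e)$, the points $x,y,P(\omega),P(\varrho\omega)$ form a similar copy of $T$. So we need a point $\omega\in E$ with $h(P(\omega))=h(P(\varrho\omega))=0$.

\begin{lemma}\label{lem:pi1}
The space $E$ is a connected manifold with finite fundamental group.
\end{lemma}

\begin{proof}
The bundle $E$ is the pull-back of the unit tangent bundle of $S^2$ along $u$. Its base deformation retracts to the sphere $\{(f(\xi),f(-\xi))\mid\xi\in S^2\}$. On this sphere $u$ is an odd function of $\xi$, so it has odd degree by Borsuk's theorem. Hence the Euler number of $E$ is non-zero, and the homotopy sequence of the bundle shows that $\pi_1(E)$ is finite.
\end{proof}

\subsection{Arcs on both sides of the sphere}

\begin{lemma}\label{lem:arcs}
For each component $O$ of $\R^3\setminus M$, some fiber of $E$ contains a closed arc $A$ of length $\theta$ with $P(A)\subset O$.
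\end{lemma}

\begin{proof}
Choose an open ball $B\subset O$ that touches $M$ at a point $x$, and let $\nu$ be its inner unit normal at $x$. Since $M$ misses $B$,
\[
m:=\limsup_{y\to x,\ y\in M\setminus\{x\}}\ip{u(x,y)}\nu\in[-1,0].
\]
Choose $y_j\to x$ in $M\setminus\{x\}$ such that $u(x,y_j)$ converges to a vector $u_0$ with $\ip{u_0}\nu=m$. Write $\nu=mu_0+\sqrt{1-m^2}\,e_0$ with a unit vector $e_0\perp u_0$. Let $A_0$ be the closed arc of length $\theta$ in $S(u_0^\perp)$ centered at $e_0$. For $e\in A_0$ we have $\ip e{e_0}\ge\cos(\theta/2)>0$, and therefore
\[
\ip{u_0\cos\beta+e\sin\beta}\nu-m\ \ge\ -m(1-\cos\beta)+\sqrt{1-m^2}\,\sin\beta\,\cos(\theta/2)\ =:\ 2\eta>0 .
\]
By the definition of $m$, there is a $\delta>0$ such that the truncated cone
\[
K=\{x+rw\mid 0<r<\delta,\ w\in S^2,\ \ip w\nu>m+\eta\}
\]
misses $M$. It is connected and meets $B$, so $K\subset O$. Choose arcs $A_j$ of length $\theta$ in the fibers over $(x,y_j)$ that converge to $A_0$. For large $j$ we have $P(A_j)\subset K$.
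\end{proof}

\subsection{The last two vertices}

By Lemma \ref{lem:arcs} there are arcs $A_+$ and $A_-$ of length $\theta$, each in a fiber of $E$, on which $h\circ P$ is positive and negative, respectively. By Lemmas \ref{lem:pi1} and \ref{lem:connected} there is a continuous function $G:E\to\R$ with the same signs on $A_\pm$, whose zero set $L$ is connected and contained in the zero set of $h\circ P$.

We claim that $G(\varrho\omega_+)\ge0$ for some $\omega_+\in L$. Suppose first that the fiber containing $A_+$ meets $L$. Then $A_+$ lies in a maximal open arc of this fiber on which $G>0$. This arc is longer than $\theta$, and we take for $\omega_+$ its initial point in the direction of rotation.

Otherwise $G>0$ on the whole fiber. The minimum of $G$ over a fiber is a continuous function on the connected base. It is positive for the fiber of $A_+$ and negative for the fiber of $A_-$, so it is zero for some fiber. Any zero $\omega_+$ of $G$ in that fiber proves the claim.

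The same argument for $-G$ gives $\omega_-\in L$ with $G(\varrho\omega_-)\le0$. Since $L$ is connected, $G\circ\varrho$ has a zero $\omega\in L$. Then both $\omega$ and $\varrho\omega$ lie in $L$, which proves Theorem \ref{Th:sphere}.\qed

\section{Proof of Theorem \ref{Th:length}}

Let $\Omega$ be the space of quadruples $x=(x_1,x_2,x_3,x_4)$ of distinct points of the unit sphere $S^2\subset\R^3$. The Klein four-group $V$ now acts on $\Omega$, freely, by the double transpositions of the indices. A quadruple is \emph{equilateral} for a metric if its six distances agree. It is \emph{small} if $\ip{x_i}{x_j}>0$ for all $i,j$. The main step is the following statement, which is uniform in the metric.

\begin{proposition}\label{prop:riem}
Every smooth Riemannian metric on $S^2$ has an equilateral quadruple that is not small.
\end{proposition}

\subsection{Families of small quadruples}

Let $\phi(x)$ be the unit tangent vector at $x_1$ of the round circle that runs through $x_1,x_2,x_3$ in this order. This defines a smooth $\SO(3)$-equivariant map $\phi$ from $\Omega$ to the unit tangent bundle of the round sphere.

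\begin{lemma}\label{lem:even}
Let $Y\subset\Omega$ be a compact smooth $3$-dimensional submanifold without boundary that is $V$-invariant and consists of small quadruples. Then $\phi|_Y$ has degree $0$ modulo $2$.
\end{lemma}

\begin{proof}
The center $c(x)=\sum x_i/|\sum x_i|$ is a smooth $V$-invariant map $Y\to S^2$, and $\ip{c(x)}{x_i}>0$ for all $i$. Parallel transport along the short arc from $x_1$ to $c(x)$ deforms $\phi|_Y$ into a map $\phi'$ that covers $c$.

Let $p$ be a regular value of $c$, and let $C=c^{-1}(p)$. This is a closed $1$-manifold, possibly empty, with a free $V$-action. Modulo $2$, the degree of $\phi'$ equals the degree of its restriction from $C$ to the circle of unit vectors at $p$. Orient $C/V$ and lift the orientation to $C$.

Let $z$ be a stereographic coordinate with $z(p)=0$ and $z(-p)=\infty$, and put $z_i=z(x_i)\in\mathbb C$. In this coordinate $\phi(x)$ has the direction of
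\[
\frac{(z_2-z_1)(z_3-z_1)}{z_3-z_2},
\]
and radial parallel transport does not change directions. So the degree in question is $w_{12}+w_{13}-w_{23}$, where $w_{ij}=w_{ji}$ is the winding number of $z_i-z_j$ along $C$.

The symmetry $(13)(24)$ gives $w_{12}=w_{34}$. The function $(z_1-z_2)(z_3-z_4)$ is $V$-invariant, so its winding number $2w_{12}$ is divisible by $4$. Thus $w_{12}$ is even. In the same way, $w_{13}$ and $w_{23}$ are even.
\end{proof}

\subsection{The sign of an equilateral quadruple}

Let $g_t$, $t\in[0,1]$, be the linear path of Riemannian metrics from the round metric to a given one. Let $Z\subset\Omega\times[0,1]$ be the set of all $(x,t)$ such that $x$ is equilateral for $g_t$.

\begin{lemma}\label{lem:sign}
The set $Z$ is compact. There is a continuous function $Z\to\{\pm1\}$ that is preserved by even permutations of the four points and reversed by odd ones.
\end{lemma}

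\begin{proof}
If the edge lengths tended to $0$ along a sequence in $Z$, then rescaling in a chart and passing to a subsequence would give four equidistant points in a Euclidean plane. So the edge lengths are bounded away from $0$, and $Z$ is compact.

Let $(x,t)\in Z$ have edge length $r$, and join each pair of the four points by a shortest $g_t$-geodesic. Two shortest geodesics from $x_i$ to different points $x_j,x_k$ have different initial vectors, since their lengths agree. They meet only in $x_i$, since shortest paths have no corners.

Suppose that the geodesics $x_1x_2$ and $x_3x_4$ meet in a point $p$, and let $a_i$ be the distance from $p$ to $x_i$. Then $\sum a_i=2r$ and $a_i+a_j\ge r$ for all $i\neq j$, so every $a_i$ equals $r/2$. Hence a shortest geodesic from $x_1$ to $x_3$ also passes through $p$, contrary to the previous paragraph. The same applies to the other pairs of opposite edges.

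So the six geodesics form an embedded complete graph. By the Schoenflies theorem this embedding extends to a homeomorphism from the boundary of the standard $3$-simplex to $S^2$. We assign the sign $+1$ if it preserves orientation, and $-1$ otherwise. This sign behaves as claimed under permutations.

The sign can be read off from the cyclic order of the three initial vectors at any one vertex. Replacing the geodesic $x_ix_j$ by another shortest geodesic does not affect the cyclic order at a third vertex. So the sign does not depend on the choice of geodesics. Along a convergent sequence in $Z$, a subsequence of the chosen geodesics converges, together with the initial vectors, to shortest geodesics of the limit quadruple. The three limit vectors at a vertex are distinct, so the sign is continuous.
\end{proof}

\subsection{The bordism}

\begin{proof}[Proof of Proposition \ref{prop:riem}]
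Let $Z^+\subset Z$ be the part with sign $+1$. It is compact, open in $Z$, and $V$-invariant. Its slice $Z^+_0$ at $t=0$ consists of the regular tetrahedra of one orientation. This is a single free $\SO(3)$-orbit, so $\phi$ maps it diffeomorphically onto the unit tangent bundle.

The six $g_t$-distances define a continuous $V$-equivariant map
\[
\tau:\Omega\times[0,1]\longrightarrow\R^6/\R(1,\dots,1)
\]
with zero set $Z$. The map $\tau(\cdot,0)$ is smooth near $Z_0^+$, and we check that it is transverse to $0$ there. Along a vector in the kernel of its differential, the six numbers $\ip{x_i}{x_j}$, $i<j$, have a common derivative $b$. Since $\sum x_i=0$, differentiating $|\sum x_i|^2$ gives $12b=0$. So the Gram matrix is stationary. As the $x_i$ span $\R^3$, the vector is an infinitesimal rotation. Thus the differential has rank $8-3=5$.

Suppose that all equilateral quadruples for $g_1$ are small. Choose a $V$-invariant open neighborhood $N$ of $Z^+$ whose closure is compact and misses $Z\setminus Z^+$. Take it so narrow that its slice at $t=1$ consists of small quadruples, and that $\tau(\cdot,0)$ is smooth on its slice at $t=0$.

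Since $V$ acts freely, $\tau$ is a section of a vector bundle over $N/V$. Approximate it uniformly by a smooth section that agrees with it at $t=0$ and is transverse to zero, also on the slice $t=1$. Near the frontier of $N$, the map $\tau$ is bounded away from $0$. So for a close approximation, the zero set in $N$ is a compact $V$-invariant $4$-manifold with boundary $Z_0^+\sqcup Y$, where $Y$ consists of small quadruples. The degree modulo $2$ is a bordism invariant, so $\phi|_Y$ has degree $1$. This contradicts Lemma \ref{lem:even}.
\end{proof}

\subsection{Passing to the limit}

Let $d$ be a length metric on $S^2$ that induces the usual topology. We use the following part of a theorem of Ntalampekos and Romney \cite[Theorem 1.1]{NR}. For every $\varepsilon>0$ there are a polyhedral $2$-sphere, with its length metric, and a topological embedding of it in $(S^2,d)$ that changes all distances by at most $\varepsilon$.

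By invariance of domain this embedding is a homeomorphism. Rounding off the finitely many cone points gives a smooth Riemannian sphere and changes distances arbitrarily little. Homeomorphisms of closed smooth surfaces are uniform limits of diffeomorphisms \cite{Mun}. Hence $d$ is a uniform limit of distance functions $d_j$ of smooth Riemannian metrics on the standard $S^2$.

By Proposition \ref{prop:riem}, each $d_j$ has an equilateral quadruple that is not small. A subsequence converges in $(S^2)^4$ to a quadruple whose six $d$-distances agree and in which two of the points have inner product at most $0$. These two points differ, so the common distance is positive. This proves Theorem \ref{Th:length}.\qed

\section{Concluding remarks}\label{Sec:final}

\subsection{Tetrahedra with little symmetry}

If a symmetry of a tetrahedron permutes three or four vertices cyclically, then the edge lengths force a plane of symmetry. A tetrahedron with two different half-turn symmetries is a disphenoid. So Theorem \ref{Th:sphere} covers every tetrahedron except those whose symmetry group is trivial or generated by a single half-turn.

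We do not know whether these are always inscribed as well. Section \ref{Sec:polar} needs a group that is transitive on the vertices, and Section \ref{Sec:mirror} needs two vertices that run through the same circle.

\subsection{The topological Borsuk problem}

If Theorem \ref{Th:length} held for every metric inducing the topology of $S^2$, then the topological Borsuk number of $\R^3$ would be at least $4$. Lemma \ref{lem:even} does not involve the metric. However, the sign in Lemma \ref{lem:sign} is defined by means of geodesics, and we have no substitute for it in general.

\subsection{The square peg problem}

By Theorem \ref{Th:disphenoid}, every point enclosed by a deformed sphere in $\R^3$ lies on a diagonal of a planar square with all four vertices on the sphere. The proof uses all of $\SO(3)$, so the plane of this square cannot be prescribed. It therefore gives no conclusion for a given Jordan curve.

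\begin{thebibliography}{99}
\itemsep=0pt
\small

\bibitem{AB} \textsc{A. Angel, J. Borja}, \emph{Equilateral $p$-gons in $\R^d$ and deformed spheres and mod $p$ Fadell--Husseini index}, \url{arXiv:1706.01618}, 2017.

\bibitem{BZ} \textsc{P. V. M. Blagojevi\'c, G. M. Ziegler}, \emph{Tetrahedra on deformed spheres and integral group cohomology}, Electron. J. Combin. 16(2) (2009); \url{arXiv:0808.3841}.

\bibitem{CDM} \textsc{J. Cantarella, E. Denne, J. McCleary}, \emph{Families of similar simplices inscribed in most smoothly embedded spheres}, \url{arXiv:2106.12063}, 2021.

\bibitem{Gro} \textsc{M. L. Gromov}, \emph{On simplexes inscribed in a hypersurface} (in Russian), Mat. Zametki 5 (1969), 81--89.

\bibitem{Mat} \textsc{B. Matschke}, \emph{On the square peg problem and its relatives}, \url{arXiv:1001.0186}.

\bibitem{Mey} \textsc{M. D. Meyerson}, \emph{Equilateral triangles and continuous curves}, Fund. Math. 110 (1980), 1--9.

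\bibitem{Mun} \textsc{J. R. Munkres}, \emph{Obstructions to the smoothing of piecewise-differentiable homeomorphisms}, Ann. of Math. 72 (1960), 521--554.

\bibitem{Nie} \textsc{M. J. Nielsen}, \emph{Triangles inscribed in simple closed curves}, Geom. Dedicata 43 (1992), 291--297.

\bibitem{NR} \textsc{D. Ntalampekos, M. Romney}, \emph{Polyhedral approximation of metric surfaces and applications to uniformization}, Duke Math. J. 172 (2023), 1673--1734.

\bibitem{Shn} \textsc{L. G. Shnirelman}, \emph{On certain geometrical properties of closed curves} (in Russian), Uspehi Matem. Nauk 10 (1944), 34--44.

\bibitem{Soi} \textsc{Y. Soibelman}, \emph{Topological Borsuk problem}, \url{arXiv:math/0208221}, 2002.

\bibitem{YY} \textsc{H. Yamabe, Z. Yujob\^o}, \emph{On the continuous function defined on a sphere}, Osaka Math. J. 2 (1950), 19--22.

\end{thebibliography}

\end{document}
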